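\documentclass[twoside,11pt,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\newcounter{thmcounter}
\theoremstyle{plain}
\newtheorem{thm}{Theorem \Roman{thmcounter}}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ereg}[thm]{The Cheeger--Tian regularity theorem}
\newtheorem{class}[thm]{The classification of gravitational instantons}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\II}{\mathrm{I\kern-1.5ptI}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
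\title{Selfdual Einstein metrics of finite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$ norm of the curvature of a ball in an Einstein $4$-manifold is bounded
in terms of the intersection form of a larger ball, with no assumption on the
volume. It follows that a complete oriented Ricci-flat $4$-manifold has square
integrable curvature if and only if its second Betti number is finite. Complete
selfdual Ricci-flat metrics of finite topological type are then classified, with
no hypothesis on their behaviour at infinity: they are flat, or finitely covered
by a K3 surface or a gravitational instanton. In particular Yau's
compactification conjecture holds, for a suitable complex structure, on nonflat
hyperK\"ahler $4$-manifolds with finite second Betti number, and the only
complete Ricci-flat K\"ahler metrics on $\C^2$ are the flat and Taub-NUT metrics.
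There is an application to the degeneration of selfdual Einstein metrics with
negative scalar curvature.
\end{abstract}
\maketitle

\section*{Introduction}

This paper has two purposes. The first is to show that the curvature of an
Einstein $4$-manifold is controlled locally by its topology, however collapsed
the metric may be. The second is to use this to determine the complete selfdual
Ricci-flat metrics of finite topological type.

Locally, selfdual Einstein metrics are plentiful. The Jones-Tod
correspondence~\cite{JT} and its generalization by Calderbank~\cite{Cal} produce
them from monopoles on Einstein-Weyl spaces, in families depending on arbitrary
functions, and for each sign of the scalar curvature. One would like to know
which selfdual Einstein metrics are complete. For positive scalar curvature there
are only $S^4$ and $\C P^2$~\cite{Hitchin}. For negative scalar curvature, the
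$4$-ball already carries an infinite dimensional family~\cite{LeBrun,Biquard}.
For zero scalar curvature, the simply connected examples are hyperK\"ahler, and
work of many authors, completed by Sun and Zhang~\cite{SZ}, classifies the
noncompact ones whose \emph{energy} $\int|\Rm|^2$ is finite. These are the
\emph{gravitational instantons}.

Some finiteness hypothesis is needed, since an abelian monopole on $\R^3$ with
infinitely many poles can give a complete hyperK\"ahler metric~\cite{AKL}. These
examples have infinite topological type, however, and the natural hypothesis is
a topological one. This is the setting in which Yau's conjecture~\cite{Yau},
that complete Ricci-flat K\"ahler manifolds can be compactified, is now posed.
To the best of my knowledge it has not been known whether finite topological type
implies finite energy, even for hyperK\"ahler metrics on $\R^4$.

In Theorem I~\eqref{local}, I prove that on an oriented Einstein $4$-manifold,
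\[
\int_{B(p,r)}|\Rm|^2\leq 8\pi^2\beta+C\bigl(1+\beta^{3/4}\bigr),
\]
where $\beta$ is the rank of the intersection form of $B(p,2r)$, $C$ is a
universal constant, and $r$ is at most the length scale set by the Einstein
constant. The coefficient $8\pi^2$ is sharp. The closest earlier results are the
regularity theorem of Cheeger and Tian~\cite{CT}, which assumes that the energy
is small, and the bound of Cheeger and Naber~\cite{CN}, which assumes a lower
bound on the volume. In Theorem II~\eqref{global}, the energy of a complete
oriented Ricci-flat $4$-manifold is shown to equal $8\pi^2b_2$ up to a universally
bounded error. Neither result requires selfduality.

The rest of the paper concerns selfdual metrics. In Theorem
III~\eqref{fundamental}, a nonflat selfdual Ricci-flat manifold of finite energy
is shown to have finite fundamental group, provided that this group is finitely
generated. With the classification in the finite energy case, this yields Theorem
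IV~\eqref{classification}, which describes all complete selfdual Ricci-flat
metrics of finite topological type and contains the statements about Yau's
conjecture and $\C^2$ made in the abstract. Finally, Theorem V~\eqref{bubbles}
identifies the blow-up limits of selfdual Einstein metrics with negative scalar
curvature and bounded $b_2$, when the limit has finitely generated fundamental
group. I have not been able to remove this last proviso.

The proof of Theorem I rests on~\cite{CT}, both for the regularity theorem and
for its scheme, which is to cut out a good domain, apply the Gauss-Bonnet formula,
and iterate an estimate with exponent $3/4$. In~\cite{CT} the domain has zero Euler
characteristic and its boundary term is estimated by a volume. Here the domain
contains many concentrations of curvature, and I estimate instead the
\emph{number} of curvature-scale balls that meet its boundary. This number is
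sublinear in the energy, and it bounds the Betti numbers of the boundary as well
as the boundary term. Hence most of the Euler characteristic of the domain must
come from the intersection form. A count of curvature-scale balls in terms of the
energy is also used, on closed manifolds, by Song~\cite{Song}.

Section~\ref{radius} fixes the scale at which an Einstein metric is regular, and
section~\ref{domains} constructs the domains. Theorems I and II are proven in
section~\ref{energy}. Section~\ref{heat} is independent of these, and deduces
Theorem III from an identity for the heat kernel of a hyperK\"ahler metric. The
last two sections contain the classification and the application to nonzero
scalar curvature.

\section{The energy radius}\label{radius}

All $4$-manifolds are connected and oriented, and Betti numbers are taken with
real coefficients. The norm of $\Rm$ is its norm as an endomorphism of
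$\Lambda^2$, so that $\int|\Rm|^2=8\pi^2\chi$ on a closed Einstein $4$-manifold.
The Laplacian $\Delta$ is the divergence of the gradient. Except in
section~\ref{heat}, the letters $C$ and $c$ denote positive universal constants,
whose values may change from line to line.

\begin{defn}
For a $4$-manifold $U$, possibly with boundary, $\beta(U)$ is the rank of the
intersection form on $H_2(U,\R)$.
\end{defn}

Thus $\beta(U)\leq b_2(U)$, and $\beta(U)\leq\beta(U')$ if $U\subset U'$. If
$\Omega$ is compact, then $\beta(\Omega)$ is the rank of
$H_2(\Omega)\to H_2(\Omega,\partial\Omega)$, and so
\begin{equation}\label{rank}
b_2(\Omega)\leq\beta(\Omega)+b_2(\partial\Omega).
\end{equation}

The main analytical input is the following~\cite[Theorem 0.8]{CT}.

\begin{ereg}\label{CT}
There are constants $\eps,C>0$ with the following property. Let $M$ be a
$4$-manifold with $\Ric=\lambda g$, where $|\lambda|\leq3r^{-2}$, and suppose
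that $B(x,r)$ has compact closure. If $\int_{B(x,r)}|\Rm|^2\leq\eps$, then
$|\Rm|\leq Cr^{-2}$ on $B(x,r/2)$.
\end{ereg}

For the remainder of this section and the next, $M$ is an Einstein $4$-manifold
with $|\lambda|\leq3$, and $B(p,6)$ has compact closure. I write $B_t=B(p,t)$,
fix $1\leq s<s'\leq2$, and put
\[
\delta=s'-s,\qquad e=\int_{B_{s'}\smallsetminus B_s}|\Rm|^2.
\]

\begin{defn}
The \emph{energy radius} $\rho(x)$ at $x\in B_3$ is the largest $t\leq\delta/8$
such that $\int_{B(x,t)}|\Rm|^2\leq\eps$.
\end{defn}

The function $\rho$ is positive and $1$-Lipschitz, and if $\rho(x)<\delta/8$ then
$B(x,\rho(x))$ has energy exactly $\eps$. By~\ref{CT} and the usual interior
estimates for Einstein metrics, $|\nabla^k\Rm|\leq C_k\,\rho(x)^{-2-k}$ on
$B(x,\rho(x)/4)$. Hence there is a universal $c_0\leq10^{-3}$ such that, with
\[
r(x)=c_0\,\rho(x),
\]
the map $v\mapsto\exp_x(r(x)v)$ is a local diffeomorphism on the Euclidean ball
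of radius $100$, and pulls $r(x)^{-2}g$ back to a metric within $1/100$ of the
Euclidean metric in $C^{10}$. I shall call this map the \emph{chart at $x$}. It
need not be injective, but it maps the ball of radius $t$ onto $B(x,t\,r(x))$.
Note that $\frac12r(x)\leq r(y)\leq2r(x)$ when $d(x,y)\leq100\,r(x)$.

\begin{prop}\label{cutoff}
For $x\in B_{5/2}$ and $r=r(x)$, there is a smooth function
$\psi\colon M\to[0,1]$, supported in $B(x,3r)$ and equal to $1$ on $B(x,r)$, with
$|\nabla^k\psi|\leq Cr^{-k}$ for $k\leq5$.
\end{prop}
\begin{proof}
For $y\in B(x,4r)$, let $u(y)$ be the average of $d(x,\exp_yv)$ over $v\in T_yM$
with respect to a radial mollifier supported in $|v|\leq r/10$. Then
$|u-d(x,\cdot)|\leq r/10$. In the chart at $x$, the function $u/r$ is the integral
of a bounded function against a smooth kernel with bounded derivatives. Compose
$u/r$ with a fixed function which is $1$ on $(-\infty,3/2]$ and $0$ on
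$[5/2,\infty)$.
\end{proof}

Now choose a maximal family of points $x_i\in\overline B_{s'}$ such that the balls
$B(x_i,r_i/4)$ are disjoint, where $r_i=r(x_i)$, and let $\psi_i$ be the
corresponding cutoff functions. The family is finite, and the balls $B(x_i,r_i)$
cover $\overline B_{s'}$. Nearby balls have comparable radii, so by Bishop-Gromov
comparison each $B(x_i,3r_i)$ meets at most $C$ of the others.

The next result says that some sphere about $p$ meets few of these balls.

\begin{prop}\label{count}
There is $\tau\in[s+\delta/4,s+\delta/2]$ such that the set
\[
J=\{\,j:\tau<d(p,x_j)\leq\tau+7r_j\,\}
\]
has at most $C(\delta^{-1}e^{3/4}+\delta^{-4})$ elements.
\end{prop}
\begin{proof}
For every such $\tau$, the set $J=J(\tau)$ is contained in the set $A$ of indices
with $s+\delta/4\leq d(p,x_i)\leq s+3\delta/4$. For $i\in A$, the ball
$B(x_i,\rho(x_i))$ lies in $B_{s'}\smallsetminus B_s$.

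Let $t=2^{-k}\delta/8$ with $k\geq0$. The points $x_i$ with $i\in A$ and
$t/2<\rho(x_i)\leq t$ are at least $ct$ apart, so there are at most $Ct^{-4}$ of
them, by Bishop-Gromov comparison. For the same reason, their balls
$B(x_i,\rho(x_i))$ have bounded overlap. Each of these balls has energy $\eps$
unless $\rho(x_i)=\delta/8$, so at most $Ce$ of the points have
$\rho(x_i)<\delta/8$. Summing over $k$, and splitting the sum at $t=e^{-1/4}$,
gives
\[
\sum_{i\in A}r_i\leq C\delta^{-3}+C\sum_t t\,\min(e,t^{-4})
\leq C(\delta^{-3}+e^{3/4}).
\]
The integral of $|J(\tau)|$ over the interval of length $\delta/4$ is at most
$7\sum_{i\in A}r_i$, and the result follows.
\end{proof}

\section{Domains with small boundary}\label{domains}

I next replace the ball $B_\tau$ by a domain whose boundary is regular at the
scale $r(x)$. The method is that of the chopping theorem of Cheeger and
Gromov~\cite{CG}. Since I need to know more about the boundary than their
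statement provides, the construction is given in full. It uses a uniform version
of Sard's theorem.

\begin{prop}\label{sard}
Given $K,\sigma>0$, there is $\eta>0$ such that, for any function $u$ on the
closed unit ball of $\R^4$ with $\|u\|_{C^5}\leq K$, there is a constant $w$ with
$|w|\leq\sigma$ and $|u+w|+|du|\geq\eta$ throughout the ball.
\end{prop}
\begin{proof}
Otherwise there are counterexamples $u_k$ for $\eta=1/k$, and a subsequence
converges in $C^4$ to some $u$. By Sard's theorem, $u$ has a regular value $-w$
with $|w|\leq\sigma$. Then $|u+w|+|du|$ has a positive minimum, which gives a
contradiction for large $k$.
\end{proof}

\begin{prop}\label{chop}
There is a compact domain $\Omega$, with smooth \textup(possibly empty\textup)
boundary $\Sigma$, such that $B_s\subset\Omega\subset B_{s'}$ and
\[
\Bigl|\,8\pi^2\chi(\Omega)-\int_\Omega|\Rm|^2\,\Bigr|+\sum_{k=0}^3b_k(\Sigma)
\leq C\bigl(\delta^{-1}e^{3/4}+\delta^{-4}\bigr).
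\]
\end{prop}
\begin{proof}
Take $\tau$ and $J$ from Proposition~\ref{count}. It suffices to bound the left
hand side by $C|J|$. Let $I=\{i:d(p,x_i)\leq\tau\}$ and
\[
f_0=2\prod_{i\in I}(1-\psi_i)-1.
\]
This function equals $-1$ on $\bigcup_{i\in I}B(x_i,r_i)$, which contains $B_s$,
and equals $1$ outside a compact subset of $B_{s'}$. Suppose that $|f_0(x)|<1$.
Then $x\in B(x_i,3r_i)$ for some $i\in I$, and $x\in B(x_j,r_j)$ for some
$j\notin I$. Hence $\tau<d(p,x_j)\leq\tau+3r_i+r_j\leq\tau+7r_j$, and so
\begin{equation}\label{layer}
\{|f_0|<1\}\subset\bigcup_{j\in J}B(x_j,r_j).
\end{equation}

\smallbreak\noindent\emph{The domain.}
Divide $J$ into classes $J_1,\dots,J_m$, with $m$ universal, such that the balls
$B(x_j,3r_j)$ in each class are disjoint. By bounded overlap, any function
$f_0+\sum_{j\in J}w_j\psi_j$ with $|w_j|\leq1$ has $C^5$ norm at most a universal
$K$ on the ball of radius $2$ in the chart at each $x_j$. Define inductively
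\[
f_k=f_{k-1}+\sum_{j\in J_k}w_j\psi_j,\qquad|w_j|\leq\sigma_k.
\]
For $j\in J_k$ we have $f_k=f_{k-1}+w_j$ on $B(x_j,r_j)$. By
Proposition~\ref{sard}, $w_j$ may therefore be chosen so that
$|f_k|+r_j|df_k|\geq\eta_k$ on this ball, where $\eta_k>0$ depends only on
$\sigma_k$. The later steps change the left hand side by at most
$C\sum_{l>k}\sigma_l$. Take $\sigma_1=1/4$, and then take
$\sigma_{k+1}\leq\sigma_k/2$ so small that $2C\sigma_{k+1}\leq\eta_k/2$. All these
constants are universal, and $f=f_m$ satisfies
\[
|f-f_0|\leq\tfrac12\quad\text{on }M,\qquad
|f|+r_j|df|\geq c\quad\text{on }B(x_j,r_j)\text{ for }j\in J.
\]
Let $\Omega=\{f\leq0\}$. Then $\Omega$ is compact and
$B_s\subset\Omega\subset B_{s'}$. By~\eqref{layer}, $\Sigma=\{f=0\}$ is covered by
the balls $B(x_j,r_j)$ with $j\in J$, so it is a smooth hypersurface.

In the chart at such an $x_j$, the function $f$ has bounded $C^2$ norm, and its
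gradient is bounded below on its zero set. By the implicit function theorem, the
part of this zero set in the unit ball is covered by at most $C$ small graphical
discs. Let $D_1,\dots,D_n$ be the images in $\Sigma$ of all these discs, so that
$n\leq C|J|$, and write $r_a$ for the radius $r_j$ belonging to $D_a$. The $D_a$
are connected open sets which cover $\Sigma$. Each has volume at most $Cr_a^3$,
and may be taken to have intrinsic diameter less than $r_a$. Within distance
$10r_a$ of $D_a$,
\begin{equation}\label{bounds}
|\Rm|\leq Cr_a^{-2},\qquad|\II_\Sigma|\leq Cr_a^{-1}.
\end{equation}

\smallbreak\noindent\emph{The boundary term.}
The Chern-Gauss-Bonnet formula expresses $8\pi^2\chi(\Omega)-\int_\Omega|\Rm|^2$
as the integral over $\Sigma$ of a function bounded by
$C(|\Rm|\,|\II_\Sigma|+|\II_\Sigma|^3)$. Each $D_a$ contributes at most $C$, so
the integral is at most $Cn$ in absolute value.

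\smallbreak\noindent\emph{The Betti numbers.}
Clearly $b_0(\Sigma)\leq n$, and by Poincar\'e duality it remains to bound
$b_1(\Sigma)$. For this I use a dimension count in the manner of Li~\cite{Li}.
Let $\alpha$ be a harmonic $1$-form on $\Sigma$ and let $y\in D_a$.
By~\eqref{bounds} and the Gauss equation, $\Ric_\Sigma\geq-Cr_a^{-2}$ on the
intrinsic ball $B^\Sigma(y,10r_a)$, so the Bochner formula gives
$\Delta|\alpha|^2\geq-Cr_a^{-2}|\alpha|^2$ there.

The mean value inequality of Li and Schoen~\cite{LS} bounds a nonnegative
subharmonic function at the centre of a ball by a constant times its average. The
constant depends only on the dimension and a scale invariant lower Ricci bound,
and not on the volume. Applying it to the subharmonic function
$e^{\sqrt C\,t/r_a}|\alpha|^2$ on $B^\Sigma(y,10r_a)\times\R$ gives
\[
|\alpha(y)|^2\leq\frac{C}{\vol B^\Sigma(y,r_a)}\int_\Sigma|\alpha|^2
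\leq\frac{C}{\vol D_a}\int_\Sigma|\alpha|^2.
\]
Evaluation at $y$ takes values in a space of dimension three. Therefore an
orthonormal basis $(\alpha_l)$ of the harmonic $1$-forms satisfies
$\sum_l|\alpha_l|^2\leq3C/\vol D_a$ on $D_a$. Integrating over each $D_a$ and
summing gives $b_1(\Sigma)\leq3Cn$.
\end{proof}

\section{Energy and the intersection form}\label{energy}

\addtocounter{thmcounter}{1}
\begin{thm}\label{local}
There is a constant $C$ with the following property. Let $M$ be an oriented
$4$-manifold with $\Ric=\lambda g$, where $|\lambda|\leq3r^{-2}$, and suppose
that $B(p,6r)$ has compact closure. Then, with $\beta=\beta(B(p,2r))$,
\[
\int_{B(p,r)}|\Rm|^2\leq8\pi^2\beta+C\bigl(1+\beta^{3/4}\bigr).
\]
\end{thm}
\begin{proof}
By scaling, assume that $r=1$, and let $E(t)$ be the energy of $B_t$. Given
$1\leq s<s'\leq2$, take $\Omega$ from Proposition~\ref{chop}. Either $\Omega=M$, or
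every component of $\Omega$ has nonempty boundary. In both cases,
using~\eqref{rank},
\[
\chi(\Omega)\leq2+b_0(\Sigma)+b_2(\Omega)\leq\beta+2+b_0(\Sigma)+b_2(\Sigma).
\]
Since $\delta\leq1$, it follows that
\begin{equation}\label{step}
E(s)\leq8\pi^2\beta+C\bigl(\delta^{-1}E(s')^{3/4}+\delta^{-4}\bigr).
\end{equation}
By Young's inequality, $E(s)\leq8\pi^2\beta+\frac1{32}E(s')+C\delta^{-4}$. For
$s_k=2-2^{-k-1}$, this reads
\[
E(s_k)\leq8\pi^2\beta+\tfrac1{32}E(s_{k+1})+C\,16^k.
\]
Multiply by $32^{-k}$ and sum over $k\geq0$. As $E(2)$ is finite, the result is
$E(3/2)\leq C(1+\beta)$. Now apply~\eqref{step} once more, with $s=1$ and $s'=3/2$.
\end{proof}

\begin{rems}
A multi-Taub-NUT metric with $k+1$ centres has $\beta=k$ and energy
$8\pi^2(k+1)$. Hence the leading coefficient cannot be lowered, and the constant
term cannot be omitted.

Together with~\ref{CT}, the theorem gives an a priori estimate for \emph{all}
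complete Einstein metrics with $|\lambda|\leq3$ on a manifold $M$ with finite
$b_2$. For any $r\leq1$, the curvature in a unit ball is at most $Cr^{-2}$ outside
$C(1+b_2(M))$ balls of radius $2r$. To see this, take a maximal disjoint family of
$r$-balls with energy greater than $\eps$.
\end{rems}

When $\lambda=0$, the radius $r$ is unrestricted.

\addtocounter{thmcounter}{1}
\begin{thm}\label{global}
Let $X$ be a complete oriented Ricci-flat $4$-manifold. Then the three quantities
\[
\frac1{8\pi^2}\int_X|\Rm|^2,\qquad b_2(X),\qquad\beta(X)
\]
are either all infinite, or all finite, in which case they differ by at most a
universal constant. If they are finite, then $|\Rm|=O\bigl(d(p,\cdot)^{-2}\bigr)$
at infinity.
\end{thm}
\begin{proof}
First note that $b_1(X)\leq4$, because finitely generated subgroups of $\pi_1(X)$
have polynomial growth of degree at most four~\cite{Milnor}. If $X$ is compact,
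the result is then the Gauss-Bonnet formula, so assume that $X$ is noncompact.

If $b_2(X)$ is finite, so is $\beta(X)$. If $\beta(X)$ is finite, then letting
$r\to\infty$ in Theorem I shows that the energy is finite.

Suppose now that the energy is finite. The curvature decay follows from~\ref{CT},
applied to $B(x,\frac12d(p,x))$ for distant $x$. Apply Proposition~\ref{chop} to
$R^{-2}g$, with $s=1$ and $s'=2$. For large $R$ we have $e\leq1$, and so we obtain
domains $\Omega_R$, exhausting $X$, with
\[
\Bigl|\,8\pi^2\chi(\Omega_R)-\int_{\Omega_R}|\Rm|^2\,\Bigr|\leq C,\qquad
\sum_kb_k(\partial\Omega_R)\leq C.
\]
The Mayer-Vietoris sequence and Lefschetz duality give
\begin{gather*}
b_0(\Omega_R)\leq b_0(\partial\Omega_R),\qquad
b_1(\Omega_R)\leq b_1(X)+b_1(\partial\Omega_R),\\
b_3(\Omega_R)\leq b_0(\partial\Omega_R)+b_1(\Omega_R).
\end{gather*}
Hence $b_2(\Omega_R)$ is within $C$ of $\frac1{8\pi^2}\int_X|\Rm|^2$ for large $R$.
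Finally, by~\eqref{rank}, and because every cycle is compact,
\[
b_2(\Omega_R)-C\leq\beta(X)\leq b_2(X)\leq\liminf_{R\to\infty}b_2(\Omega_R).
\qedhere
\]
\end{proof}

\section{The heat kernel and the fundamental group}\label{heat}

As in~\cite{Cal}, a metric is \emph{selfdual} if its antiselfdual Weyl curvature
vanishes. The curvature of $\Lambda^2_-$ on a selfdual Einstein manifold is then
$\frac1{12}\scal$ times the identity. In the Ricci-flat case $\Lambda^2_-$ is flat,
and so the universal cover is hyperK\"ahler. Ricci-flat K\"ahler surfaces, with
their orientation reversed, are examples.

If the holonomy of $\Lambda^2_-$ is infinite, then no finite cover is
hyperK\"ahler, and the classification of gravitational instantons does not apply.
In this section I exclude this possibility when $\pi_1$ is finitely generated.
Constants are now allowed to depend on the manifold. I shall use freely the
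Gaussian upper and lower bounds of Li and Yau~\cite{LY} for the heat kernel when
$\Ric\geq0$.

The first ingredient is a local form of the pairing between the scalar and spinor
spectra on a hyperK\"ahler background, which goes back to Hawking and
Pope~\cite{HP}.

\begin{prop}\label{identity}
Let $Y$ be a complete simply connected hyperK\"ahler $4$-manifold, with scalar
heat kernel $H_t$, and put
\[
h_t(x)=H_t(x,x),\qquad m_t(x)=\int_0^t\bigl(h_s(x)-(4\pi s)^{-2}\bigr)\,ds.
\]
Then $m_t$ is smooth and nonnegative, and
\[
-\Delta m_t\geq\frac{|\Rm|^2}{96\pi^2}-2h_t.
\]
\end{prop}
\begin{proof}
Since $\Ric=0$, the small time expansion is $h_s=(4\pi s)^{-2}(1+O(s^2))$,
locally uniformly with all derivatives. Hence $m_t$ is smooth and
$\partial_t\Delta m_t=\Delta h_t$. It is nonnegative by the comparison theorem of
Cheeger and Yau~\cite{CY}.

Let $S_0$ be the spin bundle trivialized by parallel spinors, let $S_1$ be the
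other spin bundle, and let $D\colon S_0\to S_1$ be the Dirac operator. Then
$D^*D=-\Delta$ on each of the two components. Let $k_t\geq0$ be the trace of the
kernel of $e^{-tDD^*}$ on the diagonal. As $Y$ is complete,
$\partial_te^{-tDD^*}=-De^{-tD^*D}D^*$. The kernel of $De^{-tD^*D}D^*$ is
$\sum_{a,b}\gamma_a\gamma_b^*\,\partial_{x^a}\partial_{y^b}H_t(x,y)$, where the
$\gamma_a$ are the Clifford multiplications by an orthonormal frame. Since
$\tr\gamma_a\gamma_b^*=2\delta_{ab}$, we have
$\partial_tk_t=-2\nabla_x\cdot\nabla_yH_t|_{y=x}$. Therefore
\[
\Delta h_t=\bigl(2\Delta_xH_t+2\nabla_x\cdot\nabla_yH_t\bigr)\big|_{y=x}
=\partial_t(2h_t-k_t).
\]
By the local index theorem~\cite{BGV}, $2h_t-k_t$ tends to the $\hat A$-density
$|\Rm|^2/96\pi^2$ as $t\to0$. (As a check on the sign, a K3 surface has energy
$192\pi^2$ and index $2$.) Integration gives
$\Delta m_t=2h_t-k_t-|\Rm|^2/96\pi^2$.
\end{proof}

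The second ingredient is a variant of the loop counting argument of Cheeger,
Gromov and Taylor~\cite{CGT}. It says that above the injectivity radius, volume
growth is at most cubic.

\begin{prop}\label{cubic}
Let $Y$ be a complete $4$-manifold with $\Ric\geq0$, and suppose that
$|\Rm|\leq KR^{-2}$ on $B(x,R/2)$. Let $R'=c_1R$, where $c_1=c_1(K)>0$ is small,
and let $\ell$ be the smaller of $R'$ and the injectivity radius at $x$. Then for
some $c=c(K)>0$,
\[
\vol B(x,r)\geq c\,(r/R)^3\vol B(x,R)\qquad\text{for }\ell\leq r\leq R.
\]
\end{prop}
\begin{proof}
Choose $c_1$ so that $\exp_x$ is a local diffeomorphism on the ball of radius
$100R'$ in $T_xY$, with almost Euclidean pulled back metric. For $r\geq R'/100$ the
claim follows from Bishop-Gromov comparison. Suppose then that
$\ell\leq r\leq R'/100$, so that there is a geodesic loop at $x$ of length $2\ell$.

Let $N(t)$ be the number of preimages of $x$ in the closed ball of radius $t$ in
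$T_xY$. By lifting minimal geodesics, one sees that for $t\leq R'$, each point of
$B(x,t)$ has at least $N(t)$ preimages within radius $2t$, and at most $N(2t)$
within radius $t$. Hence
\[
N(t)\vol B(x,t)\leq Ct^4,\qquad N(2t)\vol B(x,t)\geq ct^4.
\]
The loop defines a local deck transformation $\gamma$, which has no fixed points
and moves $0$ by $2\ell\leq2r$. The points $\gamma^k(0)$ cannot all remain within
radius $R'/2$, as they would then form a finite set whose centre of mass is
fixed. So within this radius, at least $cR'/r$ of them are mutually more than $4r$
apart. The closed balls of radius $2r$ about these points are disjoint, and each
contains $N(2r)$ preimages of $x$. Thus $N(R')\geq c(R'/r)N(2r)$, and
\[
\vol B(x,r)\geq\frac{cr^4}{N(2r)}\geq\frac{cr^3R'}{N(R')}
\geq c\,(r/R')^3\vol B(x,R').
\]
Bishop-Gromov comparison allows $R'$ to be replaced by $R$.
\end{proof}

\addtocounter{thmcounter}{1}
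\begin{thm}\label{fundamental}
Let $X$ be a complete selfdual Ricci-flat $4$-manifold which is not flat and has
finite energy. If $\pi_1(X)$ is finitely generated, then it is finite.
\end{thm}
\begin{proof}
Suppose that $\pi_1(X)$ is infinite, and let $Y$ be the universal cover. If $X$
were compact, $Y$ would contain a line, and so it would split and be flat. Hence
$X$ is noncompact. Choose $p\in X$ with $\Rm(p)\neq0$ and a lift $\tilde p\in Y$,
and put
\[
v(r)=\vol B(p,r),\qquad V(r)=\vol B(\tilde p,r),\qquad y(r)=r^3/V(r).
\]
For large $r$, the orbit of $\tilde p$ has at least $cr$ points in
$B(\tilde p,r)$. Translating a Dirichlet domain, as in~\cite{Anderson}, gives
$V(2r)\geq cr\,v(r)$, and so $V(r)\geq cr\,v(r)$.

The functions $h_t$ and $m_t$ of Proposition~\ref{identity} descend to $X$. I
shall estimate $m_t(x)$ from both sides, where $d(p,x)=R$ is large and
$T=\sqrt t\geq2R$. All constants are independent of $R$ and $T$.

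\smallbreak\noindent\emph{The upper bound.}
Let $\tilde x$ be a lift of $x$ at distance $R$ from $\tilde p$. By~\ref{CT},
Proposition~\ref{cubic} applies at $\tilde x$, and shows that
$\vol B(\tilde x,r)\geq cr^3/y(R)$ for $\ell\leq r\leq R$. Taking $r=\ell$ gives
$\ell^{-1}\leq Cy(R)$.

After rescaling to unit size, $B(\tilde x,\ell)$ has uniformly bounded geometry.
By the Gaussian upper bound and the maximum principle, $h_s(\tilde x)$ differs by
at most $C\ell^{-4}$, for $s\leq\ell^2$, from the corresponding value of the
Dirichlet heat kernel of this ball. The small time expansion of the latter then
gives $h_s(\tilde x)-(4\pi s)^{-2}\leq C\ell^{-4}$. For larger times, use
$h_s(\tilde x)\leq C/\vol B(\tilde x,\sqrt s)$. The result is
\begin{equation}\label{upper}
\begin{split}
m_t(x)&\leq C\ell^{-2}+Cy(R)\int_\ell^R\frac{dr}{r^2}
+C\int_R^T\frac{r\,dr}{V(r)}\\
&\leq Cy(R)^2+C\int_R^T\frac{y(r)}{r^2}\,dr.
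\end{split}
\end{equation}

\smallbreak\noindent\emph{The lower bound.}
Let $P_s$ be the heat semigroup of $X$, and $P_s^U$ the Dirichlet semigroup of a
compact domain $U$. Since $m_t\geq0$, Duhamel's principle gives
$m_t\geq\int_0^tP_s^U(-\Delta m_t)\,ds$. Using Proposition~\ref{identity}, and
letting $U$ exhaust $X$, we obtain
\[
m_t(x)\geq\frac1{96\pi^2}\int_0^tP_s|\Rm|^2(x)\,ds-2\int_0^tP_sh_t(x)\,ds.
\]
The curvature is bounded below near $p$, so the Gaussian lower bound gives
$P_s|\Rm|^2(x)\geq c/v(\sqrt s)$ for $s\geq R^2$. On the other hand,
$h_t(z)\leq C(1+d(p,z)/T)^4/V(T)$ by Bishop-Gromov comparison. Hence
$P_sh_t(x)\leq C/V(T)$ for $s\leq t$, by the Gaussian upper bound. Therefore
\begin{equation}\label{lower}
m_t(x)\geq c\int_R^T\frac{r\,dr}{v(r)}-\frac{CT^2}{V(T)}
\geq c\int_R^T\frac{y(r)}r\,dr-C\,\frac{y(T)}T.
\end{equation}

\smallbreak\noindent\emph{The contradiction.}
By volume doubling, $y(T)/T\leq C\int_{T/2}^Ty(r)r^{-2}\,dr$. Also
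$\int_R^Ty(r)r^{-2}\,dr\leq R^{-1}\int_R^Ty(r)r^{-1}\,dr$. So for large $R$ these
terms can be absorbed when~\eqref{upper} and~\eqref{lower} are combined. Letting
$T\to\infty$ gives
\[
F(R):=\int_R^\infty\frac{y(r)}r\,dr\leq Cy(R)^2=C\bigl(RF'(R)\bigr)^2.
\]
Since $F$ is positive and decreasing, this says that
$d\sqrt F/d\log R\leq-c$ for all large $R$, which is impossible.
\end{proof}

\section{Complete selfdual Ricci-flat metrics}\label{complete}

A \emph{gravitational instanton} will mean a complete hyperK\"ahler $4$-manifold
of finite energy which is neither compact nor flat. Its \emph{periods} are the
cohomology classes of its three K\"ahler forms. I shall use the following known
results.

\begin{class}\label{known}
Let $X$ be a gravitational instanton.
\begin{enumerate}
\item $X$ has one end, on which its hyperK\"ahler structure is asymptotic to a
model of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. For some complex structure
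in the hyperK\"ahler family, $X$ is the complement of a divisor in a compact
algebraic surface. \textup(This is proven in~\textup{\cite{SZ}}; the last statement
also relies on work on the individual types, for which see the references
there.\textup)
\item In the ALE case, $X$ contains a homology class of square $\pm2$, and the
periods do not all vanish on any such class~\textup{\cite{Kronheimer}}.
\item In the ALF case, either $X$ is a multi-Taub-NUT space with distinct
centres~\textup{\cite{Minerbe}}, or it has type $D_k$ for some $k\geq0$, and is then
determined up to scale by $k$ and its periods~\textup{\cite{CC}}. Type $D_0$ is the
Atiyah-Hitchin manifold~\textup{\cite{AH}}. Type $D_1$ has $b_2=1$, and zero periods
give the double cover of the Atiyah-Hitchin manifold. For $k\geq2$, the conclusion
of \textup{(2)} holds.
\end{enumerate}
\end{class}

\begin{prop}\label{exact}
A gravitational instanton whose periods vanish is the Taub-NUT space, the
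Atiyah-Hitchin manifold, or the double cover of the latter.
\end{prop}
\begin{proof}
Each of the last four models in~\ref{known}(1) contains $2$-tori, arbitrarily far
out, which are holomorphic for one of its complex structures. The corresponding
K\"ahler form of $X$ has nonzero integral over a distant torus, so these types are
excluded. A multi-Taub-NUT space with two or more centres contains a holomorphic
sphere. The remaining cases are dealt with by (2) and (3).
\end{proof}

\addtocounter{thmcounter}{1}
\begin{thm}\label{classification}
Let $X$ be a complete selfdual Ricci-flat $4$-manifold which is not flat, and
suppose that $b_2(X)$ is finite.
\begin{enumerate}
\item If $X$ is hyperK\"ahler, then it is a K3 surface or a gravitational instanton
of one of the six types in~\textup{\ref{known}}. In the latter case, for a suitable
complex structure, it is the complement of a divisor in a compact algebraic
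surface.
\item If $\pi_1(X)$ is finitely generated, then it is finite, and the universal
cover is as in \textup{(1)}. This applies to any $X$ of finite topological type.
\item If $X$ is hyperK\"ahler and $b_2(X)=0$, then it is the Taub-NUT space or the
Atiyah-Hitchin manifold.
\end{enumerate}
In particular, a complete Ricci-flat K\"ahler metric on a complex surface
diffeomorphic to $\R^4$ is flat or Taub-NUT.
\end{thm}
\begin{proof}
By Theorem II, $X$ has finite energy. A compact nonflat hyperK\"ahler $4$-manifold
is a K3 surface, so (1) follows from~\ref{known}. In case (2), Theorem III shows
that the universal cover is a finite cover. It is therefore hyperK\"ahler with
finite energy, and~\ref{known} applies again. Part (3) follows from
Proposition~\ref{exact}, because the double cover of the Atiyah-Hitchin manifold
has $b_2=1$. Finally, a simply connected Ricci-flat K\"ahler surface is
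hyperK\"ahler, while the Atiyah-Hitchin manifold has fundamental group $\Z/2$.
\end{proof}

\begin{rem}
Thus, among all the hyperK\"ahler metrics given locally by the affine monopole
equations of~\cite{Cal}, or by any other method, the only ones which extend to
complete metrics on $\R^4$ are those coming from the classical Jones-Tod
construction over Euclidean $\R^3$, with the one-pole monopoles $a+1/(2|x|)$,
$a\geq0$. The equivalence in Theorem II also shows that infinite $b_2$, as in the
examples of~\cite{AKL}, is the only cause of infinite energy.
\end{rem}

\section{Negative scalar curvature}\label{negative}

Selfdual Einstein metrics with negative scalar curvature, such as those given by
the Hitchin-LeBrun construction~\cite{Cal}, come in infinite dimensional families
on a fixed open manifold, and nothing is prescribed about their total energy.
Theorem I nevertheless restricts the way in which their curvature can blow up.

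\addtocounter{thmcounter}{1}
\begin{thm}\label{bubbles}
Let $(M_j,g_j)$ be complete selfdual Einstein $4$-manifolds with $\scal=-12$, such
that $b_2(M_j)$ is bounded and $\sup|\Rm_{g_j}|\to\infty$. Then, for a subsequence,
there are $p_j\in M_j$ and $\mu_j\to\infty$ such that $(M_j,\mu_j^2g_j,p_j)$
converges smoothly to a complete nonflat selfdual Ricci-flat manifold $X$.

Any such limit $X$ has finite energy. If $\pi_1(X)$ is finitely generated, then it
is finite, and the universal cover of $X$ is the Taub-NUT space or the double cover
of the Atiyah-Hitchin manifold.
\end{thm}
\begin{proof}
The usual point selection argument gives $p_j$ and $\mu_j\to\infty$ such that, in
the rescaled metrics, $|\Rm|(p_j)=1$ and $|\Rm|\leq4$ on balls about $p_j$ whose
radii tend to infinity. By~\ref{CT}, the ball of some fixed large radius has energy
at least $\eps$, so its volume is bounded below. The injectivity radius at $p_j$ is
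then bounded below~\cite{CGT}, and a subsequence converges smoothly.

Compact subsets of any limit $X$ embed in $M_j$ for large $j$. Hence $\beta(X)$ is
finite, and $X$ has finite energy by Theorem II. If $\pi_1(X)$ is finitely
generated, then by Theorem III the universal cover $Y$ is hyperK\"ahler with finite
energy. It suffices to show that the periods of $Y$ vanish, since this rules out a
K3 surface, and Proposition~\ref{exact} then applies.

By the Hurewicz theorem, it is enough to integrate the K\"ahler forms $\omega_a$
over a smooth map $u\colon S^2\to Y$. For large $j$, this induces a map
$u_j\colon S^2\to M_j$. Trivialize $u_j^*\Lambda^2_-$ away from the south pole by
parallel transport along the meridians from the north pole, choosing frames
$(\omega_a^j)$ which converge to $(\omega_a)$. In this frame the components of the
curvature are $\kappa_j\,u_j^*\omega_a^j$, where $\kappa_j$ is a fixed nonzero
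multiple of $\mu_j^{-2}$.

The frames obtained at the south pole along the various meridians form a closed
loop $A(\varphi)$ in $\mathrm{SO}(3)$, with $A(0)=1$. Up to sign, $A^{-1}A'$ is the
integral of the curvature along the meridian $\varphi$. Hence $A'=O(\kappa_j)$ and
$A^{-1}=1+O(\kappa_j)$, and since $\int_0^{2\pi}A'\,d\varphi=0$,
\[
\Bigl|\kappa_j\int_{S^2}u_j^*\omega_a^j\Bigr|
\leq C\,\Bigl|\int_0^{2\pi}A^{-1}A'\,d\varphi\Bigr|=O(\kappa_j^2).
\]
Dividing by $\kappa_j$ and letting $j\to\infty$ gives $\int_{S^2}u^*\omega_a=0$.
\end{proof}

\begin{rem}
The hypothesis on $\pi_1(X)$ would follow from Milnor's conjecture~\cite{Milnor}
for Ricci-flat $4$-manifolds of finite energy. It is used only in the proof of
Theorem III, to ensure that an infinite fundamental group has at least linear orbit
growth.
\end{rem}

\end{document}
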